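\documentclass{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\P{\mathbf P}
\def\E{\mathbf E}
\def\ep{\epsilon}
\def\G{\mathcal G}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The simplex maximizes the expected volume of a large random polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_n$ be the convex hull of $n$ independent uniform points in a convex
body $K\subset\R^d$ of volume one. The expected volume of $K_n$ is
conjectured to be largest when $K$ is a simplex. We prove this in every
dimension, for all $n$ beyond a threshold that depends on $d$ alone.
Simplices are the only maximizers.
\end{abstract}

\maketitle

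\section{Introduction}

Fix $d\ge2$. For a convex body $K\subset\R^d$, write $K_n$ for the convex
hull of $n$ independent uniform points of $K$. When $K$ is fixed and $n$
grows, a great deal is known about the volume $|K_n|$. Work on its mean
goes back to R\'enyi and Sulanke \cite{RS} and Efron \cite{Efr}, and for
smooth $K$ its fluctuations are Gaussian, by theorems of Reitzner
\cite{Rei} and Vu \cite{Vu}.

An older question, which grew out of Sylvester's four point problem, is how
the mean depends on $K$. The expected missing fraction
$$m_n(K)=1-\E|K_n|/|K|$$
is affinely invariant. Groemer \cite{Gro} showed that ellipsoids maximize
it. The opposite extreme is the subject of the simplex conjecture. Let
$\Delta$ be a $d$-dimensional simplex.

\begin{conjecture}\label{conj}
For every $n\ge d+1$ and every convex body $K\subset\R^d$, we have
$m_n(K)\ge m_n(\Delta)$.
\end{conjecture}

The main known cases are these.
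\begin{itemize}
\item $d=2$. Blaschke \cite{Bla} treated $n=3$, and Dalla and Larman
\cite{DL} all $n$. Giannopoulos \cite{Gia} determined the case of equality.
\item $K$ is a polytope with at most $d+2$ vertices \cite{DL}.
\item $K$ is fixed and $n$ exceeds a threshold depending on $K$. This is
due to B\'ar\'any and Buchta \cite{BB}.
\end{itemize}
Campi, Colesanti and Gronchi \cite{CCG} found necessary conditions on an
extremal body, and \cite{MM} has a recent account of the problem. To our
knowledge, the extremal body has not been identified for any pair $(d,n)$
with $d\ge3$ and $n\geq d+1$. The result of \cite{BB} does not identify it,
since the competitor may change with $n$.

We prove the conjecture for all but finitely many $n$ in each dimension.
Put $\ep(K)=1-|K|/|S|$, where $S$ is a simplex of least volume containing
$K$. This number vanishes exactly when $K$ is a simplex.

\begin{theorem}\label{main}
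There is $n_0=n_0(d)$ such that, for every $n\ge n_0$ and every convex body
$K\subset\R^d$,
$$m_n(K)-m_n(\Delta)\ \ge\ \frac{\min\{\ep(K),1/n\}}{(\log n)^{d+3}}.$$
In particular, among convex bodies of volume one, $\E|K_n|$ is maximized by
simplices and by no other body.
\end{theorem}

Let $f_i$ count $i$-dimensional faces. Efron's identity \cite{Efr} states
that $\E f_0(K_{n+1})=(n+1)m_n(K)$. For $d=3$ the polytope $K_n$ is almost
surely simplicial, so $f_1=3f_0-6$ and $f_2=2f_0-4$. This gives the
following consequence.

\begin{theorem}\label{faces}
If $n>n_0(d)$ and $K$ is not a simplex, then
$\E f_0(K_n)>\E f_0(\Delta_n)$. For $d=3$ the same holds for $f_1$ and
$f_2$.
\end{theorem}

\begin{remark}
For $\ep(K)\le1/n$, the gap in Theorem \ref{main} is optimal up to the
power of the logarithm; see Section \ref{summary}. The threshold $n_0$ is
very large, and Conjecture \ref{conj} remains open below it.
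\end{remark}

The proof rests on two tools. One is a pointwise lower bound for the
probability that a point is missed, which is asymptotically sharp for the
simplex. It combines Blaschke's shaking \cite{Bla} with the slicing that
B\'ar\'any and Larman \cite{BL} used to bound the wet part from below. The
other is the concavity of the lower boundary of a convex hull when a
multiple of a function is added to the heights of the points. This is a
one-sided form of the convexity along parallel chord movements used in
\cite{CCG}.

Section 2 collects facts about the simplex. Section 3 splits Theorem
\ref{main} into three propositions, and Section 4 describes the plan. The
first proposition is proved in Sections 5 and 6, the second in Sections 7
and 8, and the third in Section 9. Section 10 is a summary. Three technical
lemmas are proved in the appendix.

\medskip\noindent{\bf Notations.}
Throughout, $n$ is large and $\ell=\log n$. The letters $c,C$ denote
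positive constants depending only on $d$, and all estimates are uniform in
$K$. A quantity is {\it negligible} if it is $O(\ell^{-B})$ for every fixed
$B$. We write $|\cdot|$ for Lebesgue measure in the dimension at hand and
$[\,\cdot\,]$ for convex hull. A {\it cap} of a convex set is its
intersection with a closed half-space. For $k\ge0$, $\log_+^kx$ is
$(\log x)^k$ if $x\ge1$ and is $0$ otherwise.

\section{Random polytopes in a simplex}

From now on $\Delta=\{y\in\R_+^d:y_1+\dots+y_d\le1\}$, and $\mu$ is the
uniform probability measure on it. Put
$$y_0=1-y_1-\dots-y_d,\qquad \Pi(y)=y_0y_1\cdots y_d,\qquad
p_n(y)=\P(y\notin\Delta_n).$$
Permutations of $y_0,\dots,y_d$ are volume-preserving affine maps, so we
may relabel these coordinates freely.

\begin{lemma}\label{basic}
{\rm(a)} $p_n(y)\le Ce^{-cn\Pi(y)}$, and $p_n(y)\ge c$ if $n\Pi(y)\le1$.

{\rm(b)} $|\{\Pi\le s\}|\le Cs\log^{d-1}(1/s)$ for $s\le1/2$. Moreover,
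$$m_n(\Delta)\le C\ell^{d-1}/n,\qquad
0\le m_n(\Delta)-m_{n+1}(\Delta)\le C\ell^{d-1}/n^2 .$$

{\rm(c)} Let $K\subset\Delta$ be a convex body with $\mu(K)=1-\ep$. Then
$\Pi\le C\ep$ on $\Delta\setminus K$. If $\ep\ge n^{-2}$, then after
relabelling there are $0<a_1\le\dots\le a_d\le1$ with
$$\sum_{i=1}^d\frac{y_i}{a_i}\ge1\ \text{ on }K,\qquad
\ep\ell^{-d}\le a_1\cdots a_d\le C\ep .$$
\end{lemma}

\begin{proof}
Suppose $y_0$ is the largest coordinate, so that
$\Pi(y)\asymp y_1\cdots y_d$. The box with centre $y$ and half-sides
$y_i/d$ lies in $\Delta$. If each of its $2^d$ orthants contains a sample
point, then $y\in\Delta_n$. If $\{z\ge0:\sum z_i/y_i\le d\}$ contains none,
then $y\notin\Delta_n$. This gives (a).

The first two bounds in (b) follow by integration. Call a sample point
pivotal if its removal takes $y$ out of the hull. By Carath\'eodory's
theorem, at most $d+1$ points are pivotal. If there is one, then one of the
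two halves of the sample does not have $y$ in its hull. Hence
$p_n-p_{n+1}\le\frac{2(d+1)}{n+1}p_{\lfloor(n+1)/2\rfloor}$, which gives
the last bound.

If $y\notin K$, half of the box above lies outside $K$, so
$\Pi(y)\le C\ep$. If $\ep\ge n^{-2}$, then by (b) some
$z\in\Delta\setminus K$ has $\Pi(z)\ge\ep\ell^{-d}$. Take an open
half-space containing $z$ and missing $K$, and relabel so that the origin
is a vertex lying deepest in it. The half-space is then
$\{\sum c_iy_i<1\}$ with all $c_i\ge0$. Put $a_i=\min\{1,1/c_i\}$. Then
$a_i\ge z_i$, and $\{y\ge0:\sum y_i/a_i<1\}\subset\Delta\setminus K$.
\end{proof}

Let $\mathcal P$ be a Poisson process of intensity $\nu$ in $\R^d_+$. By
diagonal scaling,
$$\P\big(z\notin[\mathcal P]+\R^d_+\big)=Q(\nu z_1\cdots z_d)$$
for a non-increasing function $Q$ with $0<Q(s)\le e^{-s}$. Put
$\alpha=\int_0^\infty Q(s)\,ds$. The order of magnitude in the next lemma
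is classical (see \cite{BB}). We need the constant in terms of $Q$, and
give the proof in the appendix.

\begin{lemma}\label{simplex}
$\displaystyle n\,m_n(\Delta)\le\frac{(d+1)\alpha}{(d-1)!}\,\ell^{d-1}
+O(\ell^{d-2})$.
\end{lemma}

\section{Passing from a convex body to its smallest simplex}

By affine invariance we may assume that $\Delta$ is a simplex of least
volume containing $K$. Then $|K|\ge c$, by John's theorem. Also, the
centroid of each facet of such a simplex belongs to the body \cite{Kle}.
For any convex body $K\subset\Delta$, put
$$\ep=1-\mu(K),\qquad \delta_n(K)=n\big(m_n(K)-m_n(\Delta)\big),\qquad
\Lambda=\frac{\ell}{(\log\ell)^4}.$$

\begin{proposition}\label{large}
If $\Delta$ is a simplex of least volume containing $K$ and
$n\ep\ge e^\Lambda$, then $\delta_n(K)\ge1$.
\end{proposition}

\begin{proposition}\label{middle}
Fix $A>0$ and let $n$ be large in terms of $d$ and $A$. If
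$K\subset\Delta$ contains the facet centroids and
$\ell^{-A}\le n\ep\le e^\Lambda$, then
$\delta_n(K)\ge\ell^{-d-2}\min\{1,n\ep\}$.
\end{proposition}

\begin{proposition}\label{small}
If $K\subset\Delta$ contains the facet centroids and
$0<n\ep\le\ell^{-4d-4}$, then $\delta_n(K)\ge\ell^{-d-3}n\ep$.
\end{proposition}

Together these three statements give Theorem \ref{main}.

\section{Attacking the propositions}

The number $n\ep$ measures how many points of a sample from $\Delta$ would
fall outside $K$. When it is very large, we show that $K$ has all the
corners of a simplex and at least one more. The extra corner outweighs the
error term in Lemma \ref{simplex}.

In the middle range we cannot afford that error term, and we compare the
two bodies directly. Near a facet of $\Delta$, the boundary of $K$ is the
graph of a convex function $g$. Subtracting $g$ from all heights flattens
this boundary, and can only bring the lower side of the random hull closer
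to it. Different facets require different directions, and patching them
together causes a loss. We show that the loss is a vanishing fraction of
the gain from flattening.

When $n\ep$ is small, $\delta_n(K)$ is essentially linear in the set
$\Delta\setminus K$. The part of this set near faces of codimension two
contributes with the right sign. The rest consists of thin slivers along
the facets, which we thicken until Proposition \ref{middle} applies.

\section{Volume of the wet set}

Let $L\subset\R^k$ be a closed convex set with interior points, and let
$u_1,\dots,u_k$ be affine coordinates with Jacobian $\pm1$. For $x\in L$
put
$$T_j(x)=u_j(x)-\inf\{u_j(y):\ y\in L,\ u_i(y)=u_i(x)\text{ for all }i>j\}.$$
If these infima are finite, we call $T=(T_1,\dots,T_k)$ a {\it chart} of
$L$. Each $T_j$ is concave and non-negative. The map $T$ is triangular with
unit diagonal, so it is injective and preserves volume. For $x$ in the
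interior of $L$ and $G\subset\R^k$, define
$$w_L(x)=\inf_T\prod_jT_j(x),\qquad
W_L(s;G)=\frac1s\,\big|\{x\in G\cap{\rm int}\,L:\ w_L(x)<s\}\big|,$$
and put $W_L(s)=W_L(s;L)$.

\begin{lemma}\label{charts}
Let $x$ be an interior point of $L$.

{\rm(a)} Suppose that $L$ is bounded, that $t=u_k$ is non-negative on $L$,
and that $L_\tau=L\cap\{t=\tau\}$. Then
$w_L(x)\le t(x)\,w_{L_{t(x)}}(x)$.

{\rm(b)} For every chart $T$ there is a closed half-space $H$ with
$x\in\partial H$ and $|H\cap L|\le C\prod_jT_j(x)$.

{\rm(c)} If $L\subset\R^d$ is bounded and $\nu=(n+n^{2/3})/|L|$, then for
every chart $T$,
$$\P(x\notin L_n)\ge Q\Big(\nu\prod_jT_j(x)\Big)-n^{-10},$$
where $L_n$ is the random polytope in $L$.
\end{lemma}

\begin{proof}
(a) Coordinates on the section, followed by $t$, define a chart of $L$. On
the section, its first $k-1$ components form the chart of the section, and
$T_k\le t$.

(b) The set $\{y\in L:\sum_jT_j(y)/T_j(x)>k\}$ is convex and does not
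contain $x$. Its complement in $L$ has volume at most
$(k^k/k!)\prod_jT_j(x)$. Separate $x$ from this set.

(c) With probability at least $1-n^{-10}$, the process $\mathcal P$ has at
least $n$ points in $T(L)$. Use the preimages of $n$ of them, chosen at
random, as the sample $X_1,\dots,X_n$. If $x=\sum\lambda_iX_i$ is a convex
combination, concavity gives $T(x)\ge\sum\lambda_iT(X_i)$ in every
coordinate. Hence $T(x)\in[\mathcal P]+\R_+^d$.
\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{caps}
A convex body $L\subset\R^k$ has $k+1$ disjoint caps of volume at least
$c|L|$. If $\ep(L)>0$, it has $k+2$ disjoint caps of volume at least
$c\,\ep(L)^{3k}|L|$.
\end{lemma}

In the following bounds, the constants in front of the logarithms are the
ones attained by a simplex.

\begin{lemma}\label{corner}
For a convex body $L\subset\R^k$, a cap $G$ of $L$ and $s>0$,
$$W_L(s;G)\ge\frac{1}{(k-1)!}\log_+^{k-1}\frac{c|G|}{s},\qquad
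W_L(s)\ge\frac{k+1}{(k-1)!}\log_+^{k-1}\frac{c|L|}{s}.$$
\end{lemma}\begin{proof}
In each dimension, the second bound follows from the first and Lemma
\ref{caps}. The first is clear for $k=1$. For $k\ge2$, write
$G=L\cap\{t\le h\}$ with $\min_Lt=0$ and $h\le\max_Lt$. Brunn's concavity
theorem gives $|L_\tau|\ge c(\tau/h)^{k-1}|G|/h$ for $\tau\le h/2$. By
Lemma \ref{charts}(a) and induction,
$$W_L(s;G)\ge\int_0^{h/2}W_{L_\tau}(s/\tau)\frac{d\tau}\tau
\ge\int_0^{h/2}\frac{k}{(k-2)!}
\log_+^{k-2}\frac{c(\tau/h)^k|G|}{s}\,\frac{d\tau}{\tau}.$$
The last integral equals $\log_+^{k-1}(c2^{-k}|G|/s)/(k-1)!$.
\end{proof}

\section{Proof of Proposition \ref{large}}

We claim that, for $\ell^{-3}\le ns\le\ell^3$,
\begin{equation}\label{wet}
W_K(s)\ge\frac{d+1}{(d-1)!}\,\ell^{d-1}+\ell^{d-3/2}.
\end{equation}
To see that this suffices, let $\varrho$ be the measure on $(0,\infty)$
with $\varrho((u,\infty))=Q(u+)$. Integrating Lemma \ref{charts}(c) over
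$K$ gives
$$n\,m_n(K)\ge\frac{n}{n+n^{2/3}}\int\sigma\,W_K(\sigma/\nu)\,
d\varrho(\sigma)-n^{-9}.$$
The integral of $\sigma\,d\varrho$ over $[\ell^{-2},\ell^2]$ is
$\alpha-O(\ell^{-2})$. So \eqref{wet} and Lemma \ref{simplex} yield
$\delta_n(K)\ge\alpha\ell^{d-3/2}-O(\ell^{d-2})\ge1$.

\medskip\noindent{\it Case 1: $\ep\ge e^{-\Lambda}$.}
Lemmas \ref{caps} and \ref{corner} give
$W_K(s)\ge\frac{d+2}{(d-1)!}(\ell-C\Lambda)^{d-1}$, which implies
\eqref{wet}.

\medskip
From now on $\ep<e^{-\Lambda}$. Take $a_1,\dots,a_d$ from Lemma
\ref{basic}(c), and put $\Lambda_1=\ell^{1-1/(2d)}$ and $D=5d^2$. Among the
$d+1$ numbers $\rho=\exp(-D^i\Lambda_1)$, $0\le i\le d$, there is one for
which $(\rho^D,\rho]$ contains no $a_j$. Fix it, and let $k$ be the number
of $a_j$ that are at most $\rho^D$. Since $\Lambda_1=o(\Lambda)$, every
fixed power of $\rho$ is much larger than $\ep$. In particular $k\ge1$.

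\medskip\noindent{\it Case 2: $k=1$.}
The $d+1$ caps $K\cap\{y_j\ge1-\rho/4\}$ are disjoint, and each has volume
at least $c\rho^d$. Consider the further cap
$$G=K\cap\Big\{y_1\le\frac{a_1}2\Big(y_0-\frac1{2d}\Big)\Big\}.$$
It misses the caps with $j\ne0$, on which $y_0<1/(2d)$. It also misses the
cap with $j=0$, on which $\sum_{i\ge2}y_i/a_i\le1/4$ and so
$y_1\ge3a_1/4$.

By Lemma \ref{basic}(c), $K$ contains a box
$\{C\ep\le y_1\le2C\ep,\ |y_i-1/d|\le c\text{ for }i\ge2\}$. It also
contains the centroid $(0,1/d,\dots,1/d)$. Shrink the box towards this
centroid by a factor $c\ell^{-d}$. As $a_1\ge\ep\ell^{-d}$, the image lies
in $G$, and so $|G|\ge c\ep\ell^{-d^2}$. Lemma \ref{corner} gives
$$W_K(s)\ge\frac{d+1}{(d-1)!}(\ell-C\Lambda_1)^{d-1}+c\Lambda^{d-1}.$$
This implies \eqref{wet}, because $\Lambda=\ell^{1-o(1)}$.

\medskip\noindent{\it Case 3: $k\ge2$.}
We find an extra corner in a family of $k$-dimensional sections and then
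integrate. Put $t_j=y_1+\dots+y_j$, $\tau_{d+1}=1$, and
$$J_j=\big[\rho^{2(d-j)+3},\rho^{2(d-j)+2}\big]\qquad(k<j\le d).$$
Let $k\le j\le d$, and choose $\tau_i\in J_i$ for $j<i\le d$. Let $L^j$ be
the section of $K$ by the equations $t_i=\tau_i$ $(j<i\le d)$, with
coordinates $y_1,\dots,y_j$. It lies in the simplex
$\Sigma^j=\{y\ge0:t_j\le\tau_{j+1}\}$. Define
$$s_j=\frac{s}{\tau_{j+1}\cdots\tau_d},\quad
B_j(x)=\frac{\log^{j-1}(x/s_j)}{(j-1)!},\quad
E_j=W_{L^j}(s_j)-(j+1)B_j(\tau_{j+1}^j).$$
Thus $L^d=K$, and $E_d$ is the excess that we must estimate.

Put $\ep'=\ep\rho^{-2d^2}$. Then $\ep'/s_j\ge\ep/s\ge e^{\Lambda/2}$. By
Lemma \ref{basic}(c),
$$y_1\cdots y_j\,(1-t_j/\tau_{j+1})\le\ep'\quad
\text{on }\Sigma^j\setminus L^j .$$
This has two consequences.
\begin{itemize}
\item[(i)] $L^j$ contains half of each of the $j+1$ corners of $\Sigma^j$,
that is, of its copies scaled by $1/4$ about the vertices.
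\item[(ii)] If all $b_i\le\tau_{j+1}/4$ and $b_1\cdots b_j\ge C\ep'$, then
$L^j$ contains half of the simplex $\{y\ge0:\sum y_i/b_i\le1\}$, and half
of its facet $\{\sum y_i/b_i=1\}$.
\end{itemize}

Let $b\le\tau_{j+1}/4$ satisfy $b^j\ge C\ep'$. By (i) and Lemma
\ref{corner}, each of the $j$ corners away from the origin contributes at
least $B_j(\tau_{j+1}^j)-C\ell^{j-2}$ to $W_{L^j}(s_j)$. By (ii) and Lemmas
\ref{charts}(a) and \ref{corner}, the slab $b<t_j\le\tau_{j+1}/4$
contributes at least
\begin{equation}\label{slab}
\int_b^{\tau_{j+1}/4}\frac{j}{(j-2)!}\log^{j-2}\frac{c\tau^j}{s_j}\,
\frac{d\tau}\tau\ \ge\ B_j(\tau_{j+1}^j)-B_j(b^j)-C\ell^{j-2}.
\end{equation}
Therefore
\begin{equation}\label{excess}
E_j\ge W_{L^j}(s_j;\{t_j\le b\})-B_j(b^j)-C\ell^{j-2}.
\end{equation}

First take $j=k$, $R=\rho^{-3d^2}$ and $b=Ra_k$. This choice is allowed,
since $b\le\rho^{2d^2}$ and $Ra_1\cdots a_k\ge R\ep\ell^{-d}\gg\ep'$. Let
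$G$ and $G'$ be the caps of $L^k$ defined by
$$\sum_{i<k}\frac{y_i}{a_i}+\frac{y_k}{Ra_k}\le\frac14
\qquad\text{and}\qquad \frac{t_{k-1}}{Ra_k}+\frac{y_k}{a_k}\le\frac18 .$$
Both lie in $\{t_k\le b\}$. By (ii), $|G|\ge\ep'$ and $|G'|\ge cb^k/R$. On
$L^k$ we have $\sum_{i>k}y_i/a_i\le\rho$, and hence
$\sum_{i\le k}y_i/a_i\ge1/2$. So $y_k\ge a_k/4$ on $G$, whereas
$y_k\le a_k/8$ on $G'$. The two caps are thus disjoint. Lemma \ref{corner}
and \eqref{excess} give
$$E_k\ge c\Lambda^{k-1}-C\ell^{k-2}\log R\ge c\Lambda^{k-1}.$$

Now take $j>k$ and $b=\min J_j$. By (ii) and Lemma \ref{corner}, the right
side of \eqref{excess} is at least $-C\ell^{j-2}$. For $\tau=\tau_j\in J_j$
the slice of $L^j$ is $L^{j-1}$, so we may add $E_{j-1}$ to the integrand
in \eqref{slab}. It follows that
$$E_j\ge\int_{J_j}E_{j-1}\frac{d\tau_j}{\tau_j}-C\ell^{j-2}.$$
Since $\int_{J_j}d\tau/\tau\ge\Lambda_1$, induction gives
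$E_j\ge c\Lambda_1^{j-k}\Lambda^{k-1}$, a quantity much larger than
$\ell^{j-3/2}$. Finally,
$B_d(1)=\ell^{d-1}/(d-1)!+O(\ell^{d-2}\log\ell)$. This proves \eqref{wet}.
\qed

\section{Differences of lower hulls}

In this section and the next, $K$ is as in Proposition \ref{middle}. Write
$y=(h,x)$, where $h=y_1$ and $x=(x_2,\dots,x_d)$. The function
$g(x)=\min\{h:(h,x)\in K\}$ is convex and non-negative on the projection
$K'$ of $K$. Put
$$V(x)=nx_2\cdots x_d,\qquad b(x)=V(x)g(x),\qquad
d\omega=\frac{dx}{x_2\cdots x_d}.$$
We measure heights by $\sigma=hV(x)$, so that
$n\,dh\,dx=d\sigma\,d\omega$. Let
$$\G=\Big\{x\ge0:\ \sum x_i\le1-\frac1{8d},\ V(x)\ge n^{1/(2d)}\Big\}.$$
Then $\omega(\G)\le\ell^{d-1}$. By Lemma \ref{basic}(c), for $x\in\G$ we
have
\begin{equation}\label{chord}
b(x)\le Cn\ep\le Ce^\Lambda,\qquad
(h,x)\in K\ \text{ for }\ g(x)\le h\le\frac1{16d}.
\end{equation}

Let $N=n+\lceil\sqrt n\,\rceil$, and let $(H_i,\xi_i)$, $1\le i\le N$, be
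independent uniform points of $\Delta$. For $t>0$ and $x\in\G$, define
$$D_t(x)=V(x)\,\min\sum_i\lambda_i\big(H_i+tg(\xi_i)-tg(x)\big).$$
The minimum is over convex combinations $\sum\lambda_i\xi_i=x$ of points
$\xi_i\in K'$, and is $+\infty$ if there are none. Define $D_0$ in the same
way with $t=0$, allowing all the $\xi_i$. Then $D_t$ is concave in $t>0$,
and $D_t\ge D_0$ by Jensen's inequality.

The map $(h,x)\mapsto(h-g(x),x)$ preserves volume and sends $K$ into
$\Delta$. With probability at least $1-n^{-10}$, at least $n$ of our $N$
points lie in its image. Pulling back the first $n$ of them, we obtain
\begin{equation}\label{couple}
\P\big((g(x)+\sigma/V(x),x)\notin K_n\big)\ge\P(D_1(x)>\sigma)-n^{-10}.
\end{equation}
If $D_0(x)\le\sigma\le e^{2\Lambda}$ and $\Delta_N$ contains
$(\frac1{16d},x)$, then it contains $(\sigma/V(x),x)$. So Lemma
\ref{basic}(a) gives, for $x\in\G$ and $\sigma\le e^{2\Lambda}$,
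\begin{equation}\label{model}
p_N(\sigma/V(x),x)-n^{-10}\le\P(D_0(x)>\sigma)\le Ce^{-c\sigma}.
\end{equation}
The gain from flattening at $x$ is
$$\gamma(x)=\E\min\{D_1(x),e^{2\Lambda}\}-\E\min\{D_0(x),e^{2\Lambda}\}
\ \ge0 .$$

Put $q=1+1/(100d)$. A {\it block} in direction $i$ is a segment $I$ along
which $x_i$ runs over an interval $[q^m,q^{m+1})$, $m\in\mathbb Z$, while
the other coordinates stay fixed. It is {\it admissible} if the concentric
segment of three times its length lies in $\G$. In that case put
$$V_I=\min_IV,\qquad \beta(I)=V_I\,|I|\,g''(I),$$
where $g''$ is the second derivative of $g$ along the line, viewed as a
measure. By \eqref{chord} and convexity, $\beta(I)\le Cn\ep$.

\begin{lemma}\label{gain}
For every admissible block $I$ in direction $i$,
$$\int_I\gamma(x)\frac{dx_i}{x_i}\ge c\log(1+\beta(I)).$$
\end{lemma}

\begin{proof}
Assume $\beta=\beta(I)>0$, and put
$f(t)=\int_I\E\min\{D_t,e^{2\Lambda}\}\,dx_i/x_i$. This function is concave
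for $t>0$. Also $f(t)\ge f(0)$, and $f(0)\le C$ by \eqref{model}. We first
show that
\begin{equation}\label{loggrowth}
f(t)\ge c\log(t\beta)\qquad\text{for }\ C\le t\beta\le e^{2\Lambda}.
\end{equation}

Let $r\le1/2$ be a power of $1/2$ with $r^3t\beta>2$. Cut $I$ into pieces
of length $r|I|$. One piece $I'$ has $g''(I')\ge rg''(I)$. Take $x\in I'$
and $\sigma\in(1/(2r),1/r]$, and put $h=\sigma/V(x)$. The symmetric second
difference of $tg$ at $x$, with step $2r|I|$, is at least
$tr^2\beta/V_I>2h$. Let $\lambda$ be the slope of a tangent to $tg$ at $x$
in direction $i$. On at least one side, $tg$ rises more than $h$ above this
tangent within distance $2r|I|$.

Let $L$ be the epigraph of $tg$ over $K'$, and let $z=(tg(x)+h,x)$. Use the
chart of $L$ with $u_1=\pm y_i$, with $u_2=y_1-\lambda y_i$, and with the
remaining $y_l$ as the other coordinates. For a suitable choice of sign,
$$\prod_jT_j(z)\le2r|I|\cdot h\cdot\prod_{l\ne i}x_l\le C/n .$$
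By Lemma \ref{charts}(b), some half-space bounded by a hyperplane through
$z$ meets $L$ in volume at most $C/n$. As this volume is finite, it is a
lower half-space. With probability at least $c$ it contains none of the
points $(H_j+tg(\xi_j),\xi_j)$, and then $D_t(x)>\sigma$.

Integrating over $x\in I'$ and $\sigma$, we see that each $r$ contributes
at least $c$ to $f(t)$. The ranges of $\sigma$ for different $r$ are
disjoint and lie below $e^{2\Lambda}$. This proves \eqref{loggrowth}.

Let $M$ be a large constant. If $\beta\ge M$, then \eqref{loggrowth} gives
$f(1)-f(0)\ge c\log\beta$. If $\beta<M$, take $t=M/\beta$. Then
$f(t)-f(0)\ge1$, and concavity gives $f(1)-f(0)\ge1/t=\beta/M$.
\end{proof}

\section{Proof of Proposition \ref{middle}}

\noindent{\it Patching.}
Put $\theta=(\log\ell)^2/\ell$. Then $\theta\Lambda\to0$, while
$n^{-c\theta}$ is negligible. On the interior of $\Delta$ define
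$$\phi_i(y)=\frac{(y_i-\frac1{4d})_+}{\sum_l(y_l-\frac1{4d})_+},\qquad
\psi_j(y)=\frac{y_j^{-\theta}}{\sum_ly_l^{-\theta}},\qquad
\chi_{ij}=\phi_i\psi_j,$$
where all indices run from $0$ to $d$. The $\chi_{ij}$ sum to one. We treat
$\chi_{01}$. Every pair $i\ne j$ is handled in the same way after
relabelling.

For $x\in\G$ and $\sigma\le e^{3\Lambda}$, the value
$\chi_{01}(\sigma/V(x),x)$ differs by at most $n^{-c}$ from
$$\chi(\sigma,x)=\frac{\phi_0(0,x)}{1+\sigma^\theta S(x)},\qquad
S(x)=V(x)^{-\theta}\Big(\big(1-\sum x_i\big)^{-\theta}
+\sum x_i^{-\theta}\Big).$$
By \eqref{chord} and \eqref{couple}, up to a negligible error,
\begin{equation}\label{lowerK}
n\int_K\chi_{01}(y)\,\P(y\notin K_n)\,dy\ge
\int_\G\int_0^{e^{2\Lambda}}\chi(\sigma+b,x)\,\P(D_1>\sigma)\,
d\sigma\,d\omega .
\end{equation}
We claim that, again up to a negligible error,
\begin{equation}\label{upperD}
n\int_\Delta\chi_{01}\,p_N\,dy\le
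\int_\G\int_0^{e^{2\Lambda}}\chi(\sigma,x)\,\P(D_0>\sigma)\,
d\sigma\,d\omega .
\end{equation}
By Lemma \ref{basic}(a), only the set $\{n\Pi\le\ell^2\}$ matters, and its
volume is $O(\ell^{d+1}/n)$. On this set the smallest coordinate is at most
$n^{-1/d+o(1)}$. So $\psi_1$ is negligible there unless
$h\le n^{-2/(3d)}$. For the same reason, the terms $\chi_{ii}$ can be
ignored altogether. The points with $h\le n^{-2/(3d)}$ and
$V(x)<n^{1/(2d)}$ have volume at most $n^{-1-c}$. The remaining points with
$\phi_0>0$ have $x\in\G$ and $\sigma\le C\ell^2$. For these we apply
\eqref{model}, which proves \eqref{upperD}.

Put $\bar\chi(x)=\chi(1,x)$. Since $\theta\Lambda\to0$, we have
$\chi(\sigma,x)\ge\bar\chi(x)/2$ for $\sigma\le e^{3\Lambda}$, and
$\chi(\sigma,x)\le2\bar\chi(x)$ for $\sigma\ge e^{-\Lambda}$. So the right
side of \eqref{lowerK} exceeds that of \eqref{upperD} by at least
$\Gamma/2-\mathcal L$, where
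$$\Gamma=\int_\G\bar\chi\,\gamma\,d\omega,\qquad
\mathcal L=\int_\G\int_0^{e^{2\Lambda}}
\big(\chi(\sigma,x)-\chi(\sigma+b,x)\big)\P(D_0>\sigma)\,d\sigma\,d\omega .$$
By Lemma \ref{basic}(b), $n(m_n(\Delta)-m_N(\Delta))$ is negligible. Also
$1/|K|\ge1/|\Delta|=d!$. Summing over the pairs, we get, up to a negligible
error,
\begin{equation}\label{total}
\delta_n(K)\ge d!\sum_{i\ne j}\big(\Gamma_{ij}/2-\mathcal L_{ij}\big).
\end{equation}

\medskip\noindent{\it The loss is a small part of the gain.}
If all $x_i>e^{-3\Lambda}$, then $S(x)$ is negligible. If
$V(x)\le2n^{1/(2d)}$, then $V(x)\min x_i\le Cn^{-1/(2d)}$, so $1/S(x)$ is
negligible. Such $x$ contribute negligibly to $\mathcal L$, and so do the
heights $\sigma\le e^{-\Lambda}$. Let $\G'$ be the set of the remaining
$x\in\G$ with $\phi_0(0,x)>0$. We have
$$\chi(\sigma,x)-\chi(\sigma+b,x)\le
\theta\,\chi(\sigma,x)\log(1+b/\sigma),$$
and, for $b\le Ce^\Lambda$,
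$$\int_{e^{-\Lambda}}^\infty\log(1+b/\sigma)\,e^{-c\sigma}\,d\sigma
\le C\Lambda\min\{1,b\}.$$
Hence, up to a negligible error,
\begin{equation}\label{loss}
\mathcal L\le C\theta\Lambda\int_{\G'}\bar\chi\,\min\{1,b\}\,d\omega .
\end{equation}

Let $x\in\G'$, and choose $i$ with $x_i\le e^{-3\Lambda}$. Regard $g$ as a
function of the $i$th coordinate alone, and put $R=e^{2\Lambda}x_i$. As $g$
is convex and non-negative, $-g'(R+)\le2g(R/2)/R$. Taylor's formula gives
$$g(x_i)\le g(R)+2g(R/2)+\int_{(x_i,R]}t\,g''(dt).$$
Multiply by $V(x)$ and use \eqref{chord} for the first two terms. This
yields
$$b(x)\le Ce^{-\Lambda}+C\sum_I\frac{x_i}{|I|}\,\beta(I),$$
where $I$ runs over the $O(\ell)$ blocks of this line that meet $[x_i,R]$.
These blocks are admissible. They satisfy $x_i\le C|I|$ and
$\inf_I\bar\chi\ge\bar\chi(x)/2-Ce^{-\Lambda}$. For a fixed block,
$$\int_0^{C|I|}\min\Big\{1,\frac{Cx_i}{|I|}\beta(I)\Big\}\frac{dx_i}{x_i}
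\le C\log(1+\beta(I)).$$
Apply Lemma \ref{gain}, sum over the blocks, integrate over the other
coordinates, and sum over $i$. We find that the integral in \eqref{loss} is
at most $C\Gamma$ plus a negligible term. Since $\theta\Lambda\to0$,
\eqref{total} becomes, up to a negligible error,
\begin{equation}\label{net}
\delta_n(K)\ge c\sum_{i\ne j}\Gamma_{ij}.
\end{equation}

\medskip\noindent{\it The gain is not negligible.}
Label the coordinates as in Lemma \ref{basic}(c). We show that
\begin{equation}\label{positive}
\Gamma_{01}\ge c\,\ell^{-d-1}\min\{1,n\ep\},
\end{equation}
which together with \eqref{net} finishes the proof.

Let $x(r)$ be the linear path with $x(0)=(a_2,\dots,a_d)/(2d)$ and
$x(1)=(1/d,\dots,1/d)$. For $0\le r\le1$ we have $x_i(r)\asymp a_i+r$.
Hence
$$V(x(r))\ge c\,n\ep\ell^{-d}/a_1\ge n^{1/d-o(1)},$$
where we used $a_1^d\le C\ep$. Let $B(r)$ be the ball of radius $1/(100d)$
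about $x(r)$ in the coordinates $z_i=x_i/x_i(r)$. Every block meeting
$B(r)$ is admissible. On such a block $\phi_0(0,x)\ge c$ and
$S\le C(Va_1)^{-\theta}\le C$, so $\bar\chi\ge c$.

The function $\varphi(r)=g(x(r))$ is convex and non-negative on a
neighbourhood of $[0,1]$. We have $\varphi(0)\ge a_1/2$, and
$\varphi(1)=0$ because $K$ contains the facet centroid. Therefore
$$a_1/2\le\int_{(0,1]}r\,\varphi''(dr).$$
Cut $[0,1]$ into $O(\ell)$ intervals, where the interval at $r$ has length
comparable to $a_2+r$, with a small constant. One of them, at some $r$,
carries at least $ca_1/\ell$ of this integral. So $\varphi$ has a second
difference of size at least $ca_1/\ell$, at three points that correspond to
points of the concentric half of $B(r)$.

Let $u\ge0$ be $g$ minus a supporting affine function at $x(r)$. Then
$u\ge ca_1/\ell$ somewhere in that half-ball. Since $u$ is subharmonic in
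the coordinates $z_i$, its mean over $\partial B(r)$ is at least
$ca_1/\ell$. The spherical mean is convex in the radius and vanishes at
radius zero, so its derivative at $\partial B(r)$ is also at least
$ca_1/\ell$. By the divergence theorem, for some $i$ the measure
$\partial^2u/\partial z_i^2$ gives $B(r)$ mass at least $ca_1/\ell$.
Fubini's theorem now gives
$$\int\sum_I\beta(I)\prod_{l\ne i}\frac{dx_l}{x_l}
\ge c\,V(x(r))\,a_1/\ell\ge c\,n\ep\,\ell^{-d-1},$$
where the sum is over the blocks of the line that meet $B(r)$. Finally,
$\log(1+\beta(I))\ge\beta(I)/(1+Cn\ep)$, so Lemma \ref{gain} gives
\eqref{positive}. \qed

\section{Proof of Proposition \ref{small}}

For $z\in\Delta$ put
$$\Psi(z)=\E f_0([z,\Delta_n])-\E f_0(\Delta_{n+1}).$$
Adding $k$ points increases $f_0$ by at most $k$. So the hull of $k$
arbitrary points and at most $n+1$ uniform points has at most
$k+C\ell^{d-1}$ vertices on average. In particular
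$|\Psi|\le C\ell^{d-1}$.

Let $U=\Delta\setminus K$, and let $\mu_U$ be the uniform probability
measure on $U$. The uniform probability measure on $K$ is
$\mu-\frac{\ep}{1-\ep}(\mu_U-\mu)$. Expand its $(n+1)$st tensor power and
integrate $f_0$. The term of order $k$ is at most
$(Cn\ep)^k(k+C\ell^{d-1})/k!$ in absolute value. By Efron's identity, for
every convex body $K\subset\Delta$ with $n\ep\le1$,
\begin{equation}\label{linear}
\delta_n(K)=-\frac{n}{1-\ep}\int_U\Psi\,d\mu
+O\big((n\ep)^2\ell^{d-1}\big).
\end{equation}
It therefore suffices to prove that
\begin{equation}\label{goal}
-\int_U\Psi\,d\mu\ge c\,\ep\,\ell^{-d-2}.
\end{equation}
The following lemma, proved in the appendix, handles the points near faces
of codimension two.

\begin{lemma}\label{swallow}
If $n\Pi(z)\le\ell^{-2}$ and at least two of $z_0,\dots,z_d$ are at most
$1/\ell$, then $\Psi(z)\le-1$.
\end{lemma}

By Lemma \ref{basic}(c), every $z\in U$ satisfies the first hypothesis.
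Suppose it fails the second. Then there is $j$ such that $z_i>1/\ell$ for
all $i\ne j$. Take a form $\sum_{i=0}^dc_iy_i$ that is negative at $z$ and
non-negative on $K$, scaled so that $\min c_i=c_m=-1$. Evaluating at $z$
shows that $c_i\le\ell$ for $i\ne j$. The set where the form is negative
lies in $U$, and its $\mu$-measure is at least
$\prod_{i\ne m}(1+\max\{c_i,0\})^{-1}$. Hence
$c_j\ge c\ell^{1-d}/\ep$. So $z$ violates an inequality
\begin{equation}\label{forms}
y_j\ge\sum_{i\ne j}\lambda_iy_i,\qquad|\lambda_i|\le C\ep\ell^d,
\end{equation}
that is valid on $K$.

Let $g_j$ be the supremum of the right sides of all inequalities
\eqref{forms} valid on $K$, including the zero form. For $t>0$ put
$U_j(t)=\{y\in\Delta:y_j<tg_j(y)\}$, and let $U_j=U_j(1)\subset U$. We have
shown that $\Psi\le-1$ on $U\setminus\bigcup U_j$. Two different sets $U_j$
overlap in measure $O(\ep^2\ell^{2d})$. Hence
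\begin{equation}\label{split}
-\int_U\Psi\,d\mu\ge\mu\Big(U\setminus\bigcup U_j\Big)
-\sum_j\int_{U_j}\Psi\,d\mu-O(\ep^2\ell^{3d}).
\end{equation}

Fix $j$ with $\mu(U_j)\ge\ep\ell^{-2d-2}$. Let $F$ be the facet
$\{y_j=0\}$ and $v$ the opposite vertex. Write $y=(1-h)x+hv$ with $x\in F$.
The map $y\mapsto(1-h)y+hv$ takes $\Delta$ onto $\Delta\cap\{y_j\ge h\}$.
So $\E f_0([x,\Delta_n])$ equals the expectation of
$f_0([(1-h)x+hv,\Delta_n])$ given that no sample point has $y_j<h$. The
expected number of such sample points is $O(nh)$. Thus, for $nh\le1$,
$$\Psi((1-h)x+hv)=\Psi(x)+O(nh\,\ell^{d-1}).$$
In these coordinates $d\mu=d(1-h)^{d-1}dh\,dx$, where $dx$ is the uniform
probability measure on $F$, and $U_j(t)$ is given by $h<t(1-h)g_j(x)$. It
follows that, whenever $nt\ep\le\ell^{-4d-4}$, we have
$\mu(U_j(t))\asymp t\mu(U_j)$ and
\begin{equation}\label{mean}
\frac1{\mu(U_j(t))}\int_{U_j(t)}\Psi\,d\mu
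=\frac{\int_Fg_j\Psi\,dx}{\int_Fg_j\,dx}+O(\ell^{-2d-4}).
\end{equation}

Choose $t\ge1$ with $nt\ep=\ell^{-4d-4}$. The convex body
$\Delta\setminus U_j(t)$ contains all facet centroids, because $g_j$
vanishes at the centroid of $F$ and $tg_j$ is uniformly small. Moreover,
$$\ell^{-6d-7}\le n\mu(U_j(t))\le C\ell^{-4d-4}.$$
Apply Proposition \ref{middle} and \eqref{linear} to this body. They show
that the mean of $\Psi$ over $U_j(t)$ is at most $-\frac12\ell^{-d-2}$. By
\eqref{mean}, its mean over $U_j$ is at most $-\frac14\ell^{-d-2}$.

The indices $j$ with $\mu(U_j)<\ep\ell^{-2d-2}$ contribute
$O(\ep\ell^{-d-3})$ to \eqref{split}. At least one of the sets
$U\setminus\bigcup U_j,\ U_0,\dots,U_d$ has measure at least $\ep/(d+2)$.
This proves \eqref{goal}, and with it Theorem \ref{main}. \qed

\section{A summary}\label{summary}

For $n\ge n_0(d)$, both extremes of $m_n$ are now known. Ellipsoids give
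the maximum \cite{Gro}, and simplices give the minimum. The proof also
describes the gap above the minimum, uniformly in $K$.
\begin{itemize}
\item (Small deficiency) If $n\ep(K)\le1$, Theorem \ref{main} and
\eqref{linear} give
$$\ell^{-d-3}\ep(K)\le m_n(K)-m_n(\Delta)\le C\ell^{d-1}\ep(K).$$
\item (Large deficiency) If $n\ep(K)\ge e^\Lambda$, then
$m_n(K)-m_n(\Delta)\ge c\,\ell^{d-3/2}/n$, by Section 6.
\item (Bodies far from a simplex) If $\ep(K)\ge e^{-\Lambda}$, Case 1 of
Section 6 gives
$$m_n(K)\ge\Big(1+\frac1{d+1}-o(1)\Big)m_n(\Delta).$$
This is a uniform version of the asymptotic comparison in \cite{BB}.
\end{itemize}

Two questions are left open. One is Conjecture \ref{conj} for $n<n_0$,
which includes Sylvester's case $n=d+1$. The other is whether Theorem
\ref{faces} holds for all face numbers when $d\ge4$. Our comparisons use
the monotonicity of missed volume, and they reach the number of vertices
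only through Efron's identity.

\section{Appendix}

\noindent{\it Proof of Lemma \ref{simplex}.}
By Lemma \ref{basic}(a), the points with two coordinates above $1/(4d)$
contribute $O(\ell^{d-2})$ to $n\,m_n(\Delta)$. By symmetry it remains to
treat $z\in[0,1/(4d)]^d$ and to multiply by $d+1$. Put $z^i=z/2+e_i/4$.

Suppose that $z\notin\Delta_n$ while all $z^i\in\Delta_n$. Take $u$ with
$\langle u,y\rangle>\langle u,z\rangle$ on $\Delta_n$. Then
$u_i>2\langle u,z\rangle$ for every $i$. Multiplying by $z_i$ and summing
shows that $\langle u,z\rangle>0$. So the set
$\{y\ge0:\langle u,y\rangle\le\langle u,z\rangle\}$ lies in $\Delta$ and
contains no sample point.

Take $\mathcal P$ with intensity $\nu=d!\,(n-n^{2/3})$. It can be coupled
with the sample so that $\mathcal P\cap\Delta$ is contained in the sample
with probability at least $1-n^{-10}$. Hence
$$p_n(z)\le Q(\nu z_1\cdots z_d)+\sum_ip_n(z^i)+n^{-10}.$$
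Since $\Pi(z^i)\ge c\prod_{j\ne i}z_j$, the sum contributes
$O(\ell^{d-2})$. The main term is at most
$$\nu\int_{[0,1]^d}Q(\nu z_1\cdots z_d)\,dz
=\int_0^\nu Q(s)\frac{\log^{d-1}(\nu/s)}{(d-1)!}\,ds
=\frac{\alpha\,\ell^{d-1}}{(d-1)!}+O(\ell^{d-2})$$
multiplied by $d!\,n/\nu=1+O(n^{-1/3})$. \qed

\medskip\noindent{\it Proof of Lemma \ref{caps}.}
By John's theorem we may assume $B\subset L\subset kB$, where $B$ is the
unit ball. Let $0<r<1$. For a unit vector $u$, let $x_u$ be a point of $L$
farthest from $-u/r$. Then
$\langle x_u,u\rangle\ge\max_L\langle\cdot,u\rangle-Cr$. Also, $L$ lies in
a ball of radius at most $C/r$ with $x_u$ on its boundary. So a cap of $L$
of depth $cr^3$ at $x_u$ lies within distance $r$ of $x_u$. This cap
contains a homothetic copy of $L$ with ratio $cr^3$, so its volume is at
least $cr^{3k}$.

Choose a maximal set of points $x_u$ with mutual distances at least $3r$.
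Their caps are disjoint, and their convex hull contains $(1-Cr)L$. If $r$
is a small constant, there must be at least $k+1$ such points. If there are
exactly $k+1$, their hull is a simplex and $\ep(L)\le Cr$. So for
$r=c\,\ep(L)$ there are at least $k+2$. \qed

\medskip\noindent{\it Proof of Lemma \ref{swallow}.}
Relabel so that $z_0$ is the largest coordinate and $z_1\le\dots\le z_d$.
Put $\bar z_i=\max\{z_i,t\}$, with $t$ chosen so that
$\bar z_1\cdots\bar z_d=1/(n\ell)$. Then $t\le\bar z_1\le n^{-1/d}$ and
$\bar z_2\le1/\ell$. Let $\lambda$ be a large constant and
$\eta=1/(4(d+1)^2\lambda)$. Let $Y$ be the set of $y$ with
$$2\bar z_2\le y_2\le\sqrt\ell\,\bar z_2,\qquad
\bar z_i\le y_i\le(1+\eta)\bar z_i\ \ (i\ge3),\qquad
\tfrac12\le ny_1\cdots y_d\le1 .$$
Then $n|Y|\ge c\log\ell$, and $2z_1\le y_1\le\ell\bar z_1$ on $Y$.

For $y\in Y$, the point $y'=z+\lambda(y-z)$ lies in $\Delta$ and satisfies
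$$y'_0\ge\frac1{2(d+1)},\qquad y_1'\ge\frac{\lambda y_1}2,\qquad
y'_2\ge\frac{\lambda y_2}2,\qquad y'_i\ge y_i\ \ (i\ge3).$$
So $n\Pi(y')\ge c\lambda^2$, with $c$ independent of $\lambda$, while
$n\Pi(y)\le1$. By Lemma \ref{basic}(a), if $\lambda$ is large enough, then
with probability at least $c$ we have $y\notin\Delta_{n-1}$ and
$y'\in\Delta_{n-1}$. In that event, a further sample point at $y$ is a
vertex of $\Delta_n$ but not of $[z,\Delta_n]$.

Adding $z$ therefore destroys at least $c\log\ell$ vertices on average, and
creates at most one. By Efron's identity and Lemma \ref{basic}(b),
$\E f_0(\Delta_n)-\E f_0(\Delta_{n+1})\le C\ell^{d-1}/n$. Hence
$\Psi(z)\le2-c\log\ell\le-1$. \qed

\end{document}
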